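# From the Peierls–Nabarro model to continuum plasticity for curved dislocations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the macroscopic limit of the evolutionary Peierls–Nabarro model in every dimension $n\ge2$. Let $\varepsilon$ be the core width and $N$ the order of the number of dislocations. In the whole range $1\ll N\ll1/\varepsilon$, the normalized slip converges for all times to the solution of an explicit flow rule. This rule is anisotropic mean curvature flow for $N\ll|\ln\varepsilon|$ and Orowan's law for $N\gg|\ln\varepsilon|$. For $N\sim|\ln\varepsilon|$ it contains both line tension and long-range stress. We allow anisotropic kernels, external stress, arbitrary orientations and unprepared data. We also treat boundedly many dislocations, and coupled slip planes, for which there is no comparison principle.

## 1. Introduction

### 1.1 The model

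In macroscopic variables, the Peierls–Nabarro equation for the slip $u^\varepsilon$ is

$$\varepsilon\lambda\,\partial_tu^\varepsilon=\varepsilon\,\mathcal Iu^\varepsilon-W'(u^\varepsilon)+\lambda\sigma(t,x)\quad\text{in }(0,\infty)\times\mathbb R^n,\qquad u^\varepsilon(0,\cdot)=u_0^\varepsilon. \tag{1}$$

Dislocations are the transitions of $u^\varepsilon$ between consecutive integers, and $\lambda$ is the scale of the stress. The physical dimension is $n=2$. The elastic operator is

$$\mathcal Iu(x)=\mathrm{P.V.}\!\int_{\mathbb R^n}\big(u(x+z)-u(x)\big)K(z)\,dz,\qquad K(z)=\frac{g(z/|z|)}{|z|^{n+1}}.$$

We assume throughout:

* $g\in C^\infty(S^{n-1})$ is positive and even.
* $W\in C^{4,\vartheta}$ for some $\vartheta\in(0,1)$. It is $1$-periodic, zero on $\mathbb Z$ and positive elsewhere, and $\mu:=W''(0)>0$.
* $\sigma$ is bounded, continuous, and Lipschitz in $x$ uniformly in $t$.
* $u_0^\varepsilon\in BUC(\mathbb R^n)$, the space of bounded uniformly continuous functions.

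An isotropic crystal with Poisson ratio $\nu$ has $g(e)\propto1+\nu-3\nu e_2^2$ [GaM], so every $\nu\in(-1,\frac12)$ is covered.

### 1.2 Previously known results

*Straight dislocations ($n=1$).* González and Monneau [GM] derived the dynamics of finitely many dislocations, and van Meurs and Patrizi [vMP] included annihilation. Monneau and Patrizi [MP2] and Patrizi and Sangsawang [PS1, PS2] derived Orowan's law $u_t=c_0|u_x|\,\mathcal Iu$ for a continuum of dislocations.

*Finitely many curved dislocations.* Completing work of Imbert and Souganidis [IS], Patrizi and Vaughan [PV] proved convergence to mean curvature flow for a fixed number of strictly nested, equally oriented loops. They take well-prepared data, $g\equiv1$ and $\sigma=0$. Hasani and Patrizi [HP1, HP2] treat a fixed number of fronts for operators of order less than one.

*Many curved dislocations.* When the spacing is comparable to the core width, that is $N\sim1/\varepsilon$, Monneau and Patrizi [MP1] obtained a limit law defined implicitly by a cell problem. For $N\sim|\ln\varepsilon|$, Conti, Garroni and Müller [CGM] found the static $\Gamma$-limit, even for vector-valued slip. A continuum evolution with line tension and long-range stress was proposed on formal grounds by Zhu and Xiang [ZX].

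The dynamic limit $\varepsilon\to0$, $N\to\infty$ in dimension $n\ge2$ is posed as an open problem in [PV, §§1.1–1.2]. That paper also leaves open opposite orientations, collisions and external stress. We solve these problems.

### 1.3 New results

Let $\mathcal I_1w(\xi)=\mathrm{P.V.}\int_{\mathbb R}(w(\xi+s)-w(\xi))s^{-2}ds$. Let $\phi$ be the increasing solution of

$$\mathcal I_1\phi=W'(\phi),\qquad\phi(-\infty)=0,\quad\phi(0)=\tfrac12,\quad\phi(+\infty)=1,$$

and put $c_0=(\int\phi'^2)^{-1}$. Define

$$a(p)=\frac12\int_{S^{n-1}}|p\cdot e|\,g(e)\,de,\qquad \kappa(p,X)=\frac1{2|p|}\int_{S^{n-1}\cap p^\perp}(Xe\cdot e)\,g(e)\,d\mathcal H^{n-2}(e).$$

Then $\kappa(\nabla u,D^2u)=\frac12\operatorname{div}(Da(\nabla u))$ is an anisotropic mean curvature of the level sets of $u$.

Let $N=N_\varepsilon\ge1$ and write $\lambda=\varepsilon\Lambda$. Our scaling assumption is

$$\lambda\to0,\qquad N/\Lambda\to\alpha\in[0,\infty),\qquad|\ln\varepsilon|/\Lambda\to\beta\in[0,\infty). \tag{2}$$

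The limit equation is

$$\boxed{\ \partial_tu=c_0\,a(\nabla u)\big[\alpha\,\mathcal Iu+\beta\,\kappa(\nabla u,D^2u)+\sigma\big].\ } \tag{3}$$

**Theorem 1 (many dislocations).** *Assume (2) and $N\to\infty$. Suppose that $u_0^\varepsilon/N$ is uniformly bounded and converges locally uniformly to $u_0\in BUC(\mathbb R^n)$. Then (3) has a unique bounded continuous viscosity solution $u$ with $u(0,\cdot)=u_0$, and*

$$u^\varepsilon/N\to u\quad\text{locally uniformly in }[0,\infty)\times\mathbb R^n.$$

With the natural choice $\Lambda=N+|\ln\varepsilon|$, the condition $\lambda\to0$ says exactly that $\varepsilon N\to0$. Theorem 1 therefore covers the entire range in which the spacing is large compared with the core width:

| Number of dislocations | Coefficients | Limit law |
|---|---|---|
| $1\ll N\ll\lvert\ln\varepsilon\rvert$ | $\alpha=0,\ \beta=1$ | level set curvature flow |
| $N\sim\lvert\ln\varepsilon\rvert$ | $\alpha,\beta>0$ | line tension and long-range stress |
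| $\lvert\ln\varepsilon\rvert\ll N\ll1/\varepsilon$ | $\alpha=1,\ \beta=0$ | Orowan's law |

For the next result, let $\gamma_+$ be the smallest positive zero of $W'$ and $-\gamma_-$ its largest negative zero. We write $\limsup^*$ and $\liminf_*$ for the half-relaxed limits as $\varepsilon\to0$.

**Theorem 2 (boundedly many dislocations).** *Assume (2) with $N=1$, so that $\alpha=0$, and let $u_0^\varepsilon$ be uniformly bounded. Let $w$ solve (3) with datum $w_0\in BUC(\mathbb R^n)$, and let $k\in\mathbb Z$.*

1. *If $\limsup^*u_0^\varepsilon<k+\gamma_+$ on $\{w_0<0\}$, then $\limsup^*u^\varepsilon\le k$ on $\{t>0,\ w<0\}$.*
2. *If $\liminf_*u_0^\varepsilon>k-\gamma_-$ on $\{w_0>0\}$, then $\liminf_*u^\varepsilon\ge k$ on $\{t>0,\ w>0\}$.*

Taking truncated signed distances for $w_0$ recovers the main theorem of [PV]. Here, however, the fronts may have any orientation and multiplicity, and the conclusion holds through collisions. For example, suppose $W'$ has a single zero $\gamma$ in $(0,1)$ and $u_0^\varepsilon=w_0$ is arbitrary. Then $u^\varepsilon\to k$ locally uniformly in $\{t>0,\ k-1+\gamma<w<k+\gamma\}$.

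Finally, consider finitely many parallel slip planes at macroscopic distances. Slip on one plane exerts a stress on another through a smooth integrable kernel of mean zero. This leads to the system

$$\varepsilon\lambda\,\partial_tu_k^\varepsilon=\varepsilon\,\mathcal Iu_k^\varepsilon+\varepsilon\sum_{l=1}^{k_0}G_{kl}*u_l^\varepsilon-W'(u_k^\varepsilon)+\lambda\sigma_k,\qquad1\le k\le k_0. \tag{4}$$

We allow arbitrary $G_{kl}\in W^{1,1}(\mathbb R^n)$, with no sign condition. Each equation may have its own $g$ and $W$, and each $\sigma_k$ is as above.

**Theorem 3 (several slip planes).** *Assume (2) and $N\to\infty$. Suppose that each $u_k^\varepsilon(0,\cdot)/N$ is uniformly bounded and converges locally uniformly to a Lipschitz function $u_{0,k}$. Then $(u_k^\varepsilon/N)_k$ converges locally uniformly in $[0,\infty)\times\mathbb R^n$ to the unique bounded continuous viscosity solution of*

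$$\partial_tu_k=c_0\,a(\nabla u_k)\Big[\alpha\,\mathcal Iu_k+\alpha\sum_lG_{kl}*u_l+\beta\,\kappa(\nabla u_k,D^2u_k)+\sigma_k\Big],\qquad u_k(0,\cdot)=u_{0,k}.$$

### 1.4 Method

We use perturbed test functions [E] and, for Theorem 2, the geometric viewpoint of [BS]. Superpositions of layers with correctors go back to [GM, IS, MP2]. Three ingredients make the estimates uniform in $N$.

* A curved layer has an explicit logarithmic residual, up to a bounded error, at every distance from its core (Lemma 4). The logarithm is integrable, so these residuals can be summed over the layers.
* The corrector only has to satisfy an inequality. It can be taken to be a constant plus a fixed compactly supported function (Lemma 5).
* Only a thin window of layers enters the test function. The long-range stress is read off from $u^\varepsilon$ itself.

## 2. Preliminaries

We write $P=(t,x)$ and $Q_r(P)=(t-r,t+r)\times B_r(x)$. The part of $\mathcal I$ coming from $|z|>r$ is $\mathcal I^{>r}$. The class $C_b^\infty$ consists of functions bounded together with all derivatives. Let $H$ be the Heaviside function and $\ell(r)=\max(0,-\ln r)$. Note that (2) implies $\Lambda\to\infty$.

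The layer $\phi$ exists, is unique, belongs to $C^4$, and satisfies

$$\phi'>0,\qquad\phi'+|\phi''|\le\frac C{1+\xi^2},\qquad\Big|\phi-H+\frac1{\mu\xi}\Big|\le\frac C{\xi^2}\quad(|\xi|\ge1). \tag{5}$$

These facts are from [CS, GM, MP2] and are collected in [PV, Lemma 4.1].

Polar coordinates give, for $w\in C_b^2(\mathbb R)$,

$$\mathcal I[w(p\cdot x)]=a(p)\,(\mathcal I_1w)(p\cdot x). \tag{6}$$

The functions $a$ and $\kappa$ are smooth for $p\ne0$, and $\kappa$ is linear and nondecreasing in $X$. For $b>0$ and $p'\in\mathbb R^n$,

$$\kappa(bp,\ bX+p\otimes p'+p'\otimes p)=\kappa(p,X),\qquad|a(p)\kappa(p,X)|\le C|X|. \tag{7}$$

**The microscopic equation.** We allow the stress to depend on $\varepsilon$ and write (1) as $\mathcal P[u^\varepsilon]=\sigma^\varepsilon$, where

$$\mathcal P[v]=\varepsilon\,\partial_tv-\Lambda^{-1}\mathcal Iv+\lambda^{-1}W'(v).$$

For fixed $\varepsilon$, both (1) and (4) are Lipschitz perturbations of a convolution semigroup, so they have unique solutions in $C([0,\infty);BUC)$. Each component is a viscosity solution of its scalar equation, and the scalar equation obeys the comparison principle [JK, BI]. We use the viscosity inequality in the following form. If $v\in C_b^2$, $u^\varepsilon\le v$ on $Q_r(P)$ and $u^\varepsilon(P)=v(P)$, then

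$$\mathcal P[v](P)\le\sigma^\varepsilon(P)+\Lambda^{-1}\mathcal I^{>r}[u^\varepsilon-v](P). \tag{8}$$

Suppose $|\sigma^\varepsilon|\le L$ and $\varepsilon$ is small depending on $L$. For $k\in\mathbb Z$, the constant $k+2L\lambda/\mu$ is a supersolution and $k-2L\lambda/\mu$ is a subsolution. Hence

$$|u^\varepsilon|\le\|u_0^\varepsilon\|_\infty+2. \tag{9}$$

The equation is invariant under adding integers. The substitution $(u,W(\cdot),\sigma)\mapsto(-u,W(-\,\cdot),-\sigma)$ preserves our assumptions and $c_0$. It therefore suffices to prove upper bounds.

**The limit equation.** Suppose a bounded upper semicontinuous function $u$ is touched from above at $P$ by a smooth function. Then $\mathcal Iu(P)=\lim_{r\to0}\mathcal I^{>r}u(P)$ exists in $[-\infty,\infty)$, by monotone convergence.

**Definition.** Let $\sigma$ be continuous, and bounded on bounded time intervals. A bounded upper semicontinuous $u$ on $[0,\infty)\times\mathbb R^n$ is a *subsolution* of (3) if there is a constant $C_u$ with the following property. Whenever $f$ is smooth and $u-f$ has a local maximum at a point with $t>0$, then at that point:

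* **(i)** $f_t\le c_0a(\nabla f)[\alpha\mathcal Iu+\beta\kappa(\nabla f,D^2f)+\sigma]$ if $\nabla f\ne0$;
* **(ii)** $f_t\le C_u|D^2f|$ if $\nabla f=0$.

The term $\alpha\mathcal Iu$ is omitted when $\alpha=0$. Supersolutions are defined symmetrically, and a solution is both.

*Remark.* This is equivalent to the usual definition with semicontinuous envelopes, by the argument of [BG]. Indeed, near a strict maximum of $u-f$ with $\nabla f=0$, maximize $u(t,x)-f(t,y)-|x-y|^4/\eta$. If $x\ne y$, then (i) applies to a translate of $f$, with $\mathcal Iu$ bounded above. If $x=y$, then $D^2f(t,y)\ge0$ and (ii) gives $f_t(t,y)\le0$. Letting $\eta\to0$ yields the usual condition $f_t\le c_0\beta\max_{|e|=1}a(e)\kappa(e,D^2f)$.

## 3. Barriers with many layers

### 3.1 One curved layer

The logarithmic emergence of curvature from kernels of this type is known in other forms [DFM, IS, PV]. We need a pointwise version that is uniform in the distance to the layer.

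**Lemma 4.** *Let $d\in C^3(\mathbb R^n)$ have derivatives of orders $1,2,3$ bounded by $A$. At any point $x$ where $|\nabla d|\ge1/A$,*

$$\mathcal I[\phi(d/\varepsilon)]=\frac{a(\nabla d)}\varepsilon W'(\phi(d/\varepsilon))+\kappa(\nabla d,D^2d)\,\ell(\varepsilon+|d|)+O_A(1).$$

*Proof.* Put $p=\nabla d(x)$, $\xi=d(x)/\varepsilon$ and $\kappa_0=\kappa(p,D^2d(x))$. Choose coordinates $z=(z',z_n)$ with $p=|p|e_n$, and write

$$d(x+z)-d(x)=|p|\,(z_n+q(z)),\qquad q_0(z)=\frac{D^2d(x)z\cdot z}{2|p|}.$$

Then $q=q_0+O(|z|^3)$ and $|q|,|q_0|\le C_1|z|^2$, with $C_1=C_1(A)\ge1$.

Let $D$ be the left side of the claimed identity minus the first term on the right. By (6),

$$D=\int\big[\phi(d(x+z)/\varepsilon)-\phi(\xi+p\cdot z/\varepsilon)\big]K(z)\,dz,$$

and this integral converges absolutely. Inserting $\phi(r)=\int\phi'(s)1_{\{r>s\}}ds$ gives

$$D=\int\phi'(s)\,J\Big(\frac{\varepsilon(s-\xi)}{|p|}\Big)ds,\qquad J(y)=\int\big[1_{\{z_n+q(z)>y\}}-1_{\{z_n>y\}}\big]K(z)\,dz.$$

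Fubini's theorem applies because, for fixed $z$, the bracket has the same sign for all $y$. We claim that

$$J(y)=\kappa_0\,\ell(|y|)+O(1)\qquad(y\ne0). \tag{10}$$

Put $\bar z=(z',y)$, $\varrho=|\bar z|$ and $r_1=1/(4C_1)$. Where the bracket is nonzero, $|z-\bar z|\le C_1|z|^2$. If also $|z|<r_1$, then $|z|/2\le\varrho\le2|z|$. So we may restrict the integral to

$$Z=\{\varrho<r_1/4,\ |z_n-y|\le4C_1\varrho^2\},$$

because the rest of the support lies in $\{|z|\ge r_1/8\}$ and contributes $O(1)$.

On $Z$ we have $|z-\bar z|\le\varrho/4$, and therefore

$$K(z)=K(\bar z)+O(\varrho^{-n}),\qquad q(z)=q_0(\bar z)+O(\varrho^3).$$

On each vertical segment of $Z$, replacing $q(z)$ by $q_0(\bar z)$ changes the bracket only on a set of length $O(\varrho^3)$. The integral over the segment is thus $(Kq_0)(\bar z)+O(\varrho^{2-n})$. The error has a bounded integral over $z'\in\mathbb R^{n-1}$, $|z'|<r_1$.

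The function $Kq_0$ is homogeneous of degree $1-n$. The region $|z'|\le|y|$ therefore contributes $O(1)$. On $|z'|>|y|$ we may replace $(Kq_0)(z',y)$ by $(Kq_0)(z',0)$, since the difference is $O(|y||z'|^{-n})$ and has a bounded integral. Polar coordinates in $z'$ now give (10).

Since $|\ell(r)-\ell(r')|\le|\ln(r/r')|$, it remains to check that

$$\sup_\xi\int\phi'(s)\,\Big|\ln\frac{|s-\xi|}{1+|\xi|}\Big|\,ds<\infty.$$

Where $|s-\xi|\ge(1+|\xi|)/2$, the absolute value of the logarithm is at most $\ln(2+2|s|)$. Elsewhere $\phi'(s)\le C(1+|\xi|)^{-2}$, and the absolute value of the logarithm has integral $C(1+|\xi|)$. ∎

### 3.2 A one-sided corrector

Let $\mathcal L=-\mathcal I_1+W''(\phi)$.

**Lemma 5.** *If $c>c_0F$ and $\mu M>F$, there is $\psi\in C_c^\infty(\mathbb R)$ such that*

$$c\,\phi'+\mathcal L[M+\psi]>F\quad\text{on }\mathbb R.$$

*Proof.* The operator $\mathcal L$ is self-adjoint on $L^2$ with domain $H^1$. It is a compact perturbation of the isomorphism $-\mathcal I_1+\mu:H^1\to L^2$. Since $\mathcal L\phi'=0$,

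$$\langle\mathcal Lw,w\rangle\ge\frac12\iint\frac{\phi'(s)\phi'(s')}{|s-s'|^2}\Big(\frac w{\phi'}(s)-\frac w{\phi'}(s')\Big)^2ds\,ds'.$$

This is an identity for $w\in C_c^\infty$, and Fatou's lemma extends the inequality to $H^1$. Hence the kernel of $\mathcal L$ is $\mathbb R\phi'$ and its range is $(\phi')^\perp$.

The function $G=c\phi'+MW''(\phi)-F$ satisfies

$$G(\pm\infty)=\mu M-F>0,\qquad\int G\phi'=c/c_0-F>0.$$

So we can choose a smooth $\tilde G>0$, equal to $\mu M-F$ outside a large interval, with $\int\tilde G\phi'=\int G\phi'$. By (5), $\tilde G-G\in H^1$. There is therefore $\psi_0\in H^1$ with $\mathcal L\psi_0=\tilde G-G$, and the equation gives $\psi_0\in H^2$.

The map $\mathcal L:H^2\to H^1\subset L^\infty$ is continuous and $\inf\tilde G>0$. Any $\psi\in C_c^\infty$ close enough to $\psi_0$ in $H^2$ works. ∎

### 3.3 Superposition

Fix $f\in C_b^\infty(I\times\mathbb R^n)$, where $I$ is a time interval. Fix $c_1>0$ and a smooth function $\tilde a>0$ equal to $a$ on $\{|p|\ge c_1\}$. Put $b=1/\tilde a(\nabla f)$. Let $\kappa_f=\kappa(\nabla f,D^2f)$ where $|\nabla f|\ge c_1$, and $\kappa_f=0$ elsewhere.

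Take $m$ increasing levels $s_j\in[-1,1]$ with gaps at least $h$. The levels, $m$ and $h$ may depend on $\varepsilon$, subject to $\liminf h\Lambda>0$. For fixed $M\in\mathbb R$ and $\psi\in C_c^\infty(\mathbb R)$, define

$$d_j=b\,(f-s_j),\qquad\xi_j=d_j/\varepsilon,\qquad v=\sum_j\phi(\xi_j)+\lambda\Big(M+\sum_j\psi(\xi_j)\Big). \tag{11}$$

At a given point, let $i$ be an index minimizing $|f-s_j|$, and set

$$\xi=\xi_i,\qquad S=-\frac1\Lambda\sum_{j\ne i}\frac1{d_j}.$$

Call the point *admissible* if $|\nabla f|\ge c_1$ or $|f-s_i|\ge c_1$.

**Lemma 6.** *Uniformly over admissible points at which $|S|$ is at most a fixed constant,*

$$\mathcal P[v]=bf_t\,\phi'(\xi)+\mathcal L[M+\psi](\xi)+\Big(\frac{W''(\phi(\xi))}\mu-1\Big)S-\kappa_f\,\frac{\ell(\varepsilon+\varepsilon|\xi|)}\Lambda+E+o(1), \tag{12}$$

*where $|E|\le C_f\Lambda^{-1}\sqrt{m/h}$. Apart from $g$ and $W$, the constant $C_f$ depends only on $c_1$, $\tilde a$ and the spatial $C^4$ norm of $f$.*

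*Proof.* For $j\ne i$ we have $|f-s_j|\ge|j-i|h/2$. Hence

$$\sum_{j\ne i}\xi_j^{-2}=O(\lambda^2),\qquad\sum_{j\ne i}|d_j|^{-1/2}\le C_f\sqrt{m/h}. \tag{13}$$

In particular, $\xi_j\notin\operatorname{supp}\psi$ for $j\ne i$ and small $\varepsilon$.

*Time derivative.* We have $\partial_td_j=bf_t+O(|d_j|)$ and $|d_i|\phi'(\xi)=O(\varepsilon)$. With (13), this gives $\varepsilon v_t=bf_t\phi'(\xi)+o(1)$.

*Potential.* By (5) and (13),

$$\sum_{j\ne i}(\phi-H)(\xi_j)=\frac{\lambda S}\mu+O(\lambda^2),\qquad\sum_{j\ne i}W'(\phi(\xi_j))=\lambda S+O(\lambda^2). \tag{14}$$

Periodicity and Taylor's formula give

$$\lambda^{-1}W'(v)=\lambda^{-1}W'(\phi(\xi))+W''(\phi(\xi))\big(S/\mu+M+\psi(\xi)\big)+o(1).$$

*Layers.* At an admissible point, for every $j$,

$$a(\nabla d_j)=1+O(|d_j|),\qquad\mathcal I[\phi(\xi_j)]=\varepsilon^{-1}W'(\phi(\xi_j))+\kappa_f\,\ell(\varepsilon+|d_j|)+O(1), \tag{15}$$

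with constants of the same type as $C_f$. To see this, fix a small $c_2>0$.

If $|d_j|\ge c_2$, all terms in (15) are $O(1)$. Indeed, by (5), $\phi(\xi_j)$ has bounded $C^2$ norm on a ball of fixed radius.

If $|d_j|<c_2$, admissibility forces $|\nabla f|\ge c_1$. Then $\nabla d_j=b\nabla f+O(|d_j|)$ and $a(b\nabla f)=1$. By (7), $\kappa(\nabla d_j,D^2d_j)=\kappa_f+O(|d_j|)$. Lemma 4 now gives (15), because $|\xi_jW'(\phi(\xi_j))|$ and $|d_j|\ell(|d_j|)$ are bounded.

The $d_j$ are bounded, so $1+\ell(|d_j|)\le C_f|d_j|^{-1/2}$. Summing (15) and using (13) and (14), we obtain

$$\Lambda^{-1}\mathcal I\Big[\sum_j\phi(\xi_j)\Big]=\lambda^{-1}W'(\phi(\xi))+S+\kappa_f\,\frac{\ell(\varepsilon+\varepsilon|\xi|)}\Lambda-E+o(1),$$

with $E$ as stated.

*Corrector.* The function $\Psi(z)=\sum_j\psi(\xi_j(t,x+\varepsilon z))$ is bounded by $\|\psi\|_\infty$. For fixed $R$ and small $\varepsilon$, only its $i$-th term can be nonzero on $B_R$. There, $\Psi(z)=\psi(\xi+\nabla d_i\cdot z)+O(\varepsilon|z|^2)$. By (6),

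$$\varepsilon\,\mathcal I\Big[\sum_j\psi(\xi_j)\Big]=\mathcal I\Psi(0)=a(\nabla d_i)\,\mathcal I_1\psi(\xi)+O(\varepsilon R+1/R).$$

Since $|\xi\,\mathcal I_1\psi(\xi)|$ is bounded and $R$ is arbitrary, (15) shows that this equals $\mathcal I_1\psi(\xi)+o(1)$.

Combining the four computations proves (12). ∎

## 4. Finite speed of propagation

The next lemma handles both the initial condition and the points where the gradient vanishes. It is essential that $\tau$ does not depend on $r$.

**Lemma 7.** *Suppose $\mathcal P[u^\varepsilon]=\sigma^\varepsilon$ and $\lambda\to0$, with $|\sigma^\varepsilon|\le L$, $|u^\varepsilon|\le L\Lambda$ and $|\ln\varepsilon|\le L\Lambda$. Fix $t_0\ge0$, $x_0\in\mathbb R^n$ and $r\in(0,1]$.*

**(a)** *There is $\tau=\tau(L)>0$ with the following property. If $k_\varepsilon\in\mathbb Z$ and $u^\varepsilon(t_0,\cdot)\le k_\varepsilon$ on $B_{8r}(x_0)$ for small $\varepsilon$, then*

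$$u^\varepsilon\le k_\varepsilon+O(\lambda)\quad\text{on }[t_0,t_0+\tau r^2]\times B_r(x_0).$$

**(b)** *Suppose also that $|u^\varepsilon|\le L$, and let $0<\gamma<\gamma_+$. There is $\tau=\tau(L,\gamma)>0$ with the following property. If $u^\varepsilon(t_0,\cdot)\le\gamma$ on $B_{8r}(x_0)$ for small $\varepsilon$, then $u^\varepsilon\le O(\lambda)$ on compact subsets of $(t_0,t_0+\tau r^2)\times B_r(x_0)$.*

*Proof.* The function $u^\varepsilon(t_0+r^2t,x_0+rx)$ solves the same equation with $(\varepsilon,\Lambda,\sigma^\varepsilon)$ replaced by $(\varepsilon/r,\Lambda,r\sigma^\varepsilon)$. For small $\varepsilon$ the hypotheses hold with the same $L$. So we may assume $t_0=0$, $x_0=0$, $r=1$, and in (a) we subtract $k_\varepsilon$. Part (a) then follows from this claim.

**Claim.** *If $u^\varepsilon(0,\cdot)\le2L\Lambda$ everywhere and $u^\varepsilon(0,\cdot)\le M_0\lambda$ on $B_7$, then $u^\varepsilon\le C\lambda$ on $[0,\tau]\times B_1$ for small $\varepsilon$, where $\tau=\tau(L,M_0)$.*

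Equally spaced levels would make $S$ logarithmically large at the ends of the array. We use instead the classical pile-up configuration of Stieltjes and of Eshelby, Frank and Nabarro [EFN].

Let $m=\lceil2L\Lambda\rceil+1$, and let $\sqrt{2m+1}\,s_j$ be the zeros of the Hermite polynomial $\mathsf H_m$. The function $y=e^{-x^2/2}\mathsf H_m$ solves $y''+(2m+1-x^2)y=0$. By Sturm comparison, $|s_j|<1$ and the gaps are at least $h=\pi/(2m+1)$. At the zeros we have $\mathsf H_m''=2x\mathsf H_m'$, which reads

$$\sum_{j\ne l}\frac1{s_l-s_j}=(2m+1)s_l.$$

It follows that, for every $s\in\mathbb R$ with nearest level $s_i$,

$$\Big|\sum_{j\ne i}\frac1{s-s_j}\Big|\le Cm. \tag{16}$$

Indeed, on $[s_l,s_{l+1}]$ the sum over $j\ne l,l+1$ is monotone and is $O(m)$ at both endpoints. The one remaining term has modulus at most $2/h$. Outside $[s_1,s_m]$, the modulus of the sum is at most its value at the nearest endpoint.

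Let $\chi$ be smooth and nondecreasing, with $\chi(s)=s$ on $[-2,2]$ and $\chi'=0$ outside $[-3,3]$. Use (11) with $\psi=0$, $c_1=1$ and

$$f(t,x)=\chi(|x|+Vt-5),\qquad0\le t\le\tau:=1/V.$$

Every point is admissible, and the spatial derivatives of $f$ are bounded independently of $V$. By (12) and (16), for small $\varepsilon$,

$$\mathcal P[v]\ge bf_t\,\phi'(\xi)+MW''(\phi(\xi))-C_2,$$

where $C_2=C_2(L)$ does not depend on $V$ or $M$.

Choose $M\ge M_0$ with $\mu M/2\ge C_2+L$. Choose $R$ so that $W''(\phi)\ge\mu/2$ outside $[-R,R]$. We have $f_t\ge0$ everywhere, and $f_t=V$ where $|\xi|\le R$ once $\varepsilon$ is small. Thus a large $V=V(L,M_0)$ gives $\mathcal P[v]\ge L$ everywhere.

At $t=0$ we have $v\ge M_0\lambda$ everywhere, and $v\ge m-Cm\varepsilon\ge2L\Lambda$ outside $B_7$. By comparison, $u^\varepsilon\le v$. On $[0,\tau]\times B_1$ we have $v\le Cm\varepsilon+M\lambda\le C\lambda$. This proves the Claim.

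For (b), it suffices to reach the hypothesis of the Claim at a time $o(1)$, with $M_0=M_0(L,\gamma)$. Choose $\gamma'\in(\gamma,\gamma_+)$ and $\mu'>0$ such that $W'(q)\ge\mu'q$ on $[0,\gamma']$. Fix an integer $m'\ge2L$, and put $\zeta(y)=m'/(1+e^{-y})$ and $A=2\|W''\|_\infty$. Since $\zeta'\ge\frac12\min(\zeta,m'-\zeta)$, periodicity gives

$$W'(q+\zeta)\ge W'(q)-A\zeta'.$$

Take $\omega\in C_b^\infty(\mathbb R^n)$ equal to $-1-A/\mu'$ on $B_7$ and to $1$ outside $B_8$. With $s=t/(\varepsilon\lambda)$, define

$$\tilde v=q(s)+\zeta\big(As+|\ln\varepsilon|\,\omega(x)\big),\qquad q(s)=\gamma e^{-\mu's}+C_3\lambda.$$

The interpolation bound $|\mathcal I\tilde v|\le C\|\tilde v\|_\infty^{1/2}\|D^2\tilde v\|_\infty^{1/2}$ gives $|\mathcal I\tilde v|\le C|\ln\varepsilon|$. Hence, for a large $C_3=C_3(L,\gamma)$ and small $\varepsilon$,

$$\lambda\mathcal P[\tilde v]\ge q'+\mu'q-C\lambda\ge L\lambda.$$

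Also $\tilde v\ge u^\varepsilon$ at $t=0$, so $u^\varepsilon\le\tilde v$. At $s=|\ln\varepsilon|/\mu'$, which corresponds to $t=o(1)$, we get $u^\varepsilon\le C_3\lambda+(1+m')\varepsilon\le(C_3+1)\lambda$ on $B_7$. ∎

**Lemma 8.** *Suppose $U$ is upper semicontinuous and there is $\tau>0$ such that, for every $(t,x)$ with $t>0$ and all small $r$,*

$$U(t,x)\le\max_{\overline B_{8r}(x)}U(t-\tau r^2/2,\cdot). \tag{17}$$

*Then $U$ satisfies condition (ii) of the Definition.*

*Proof.* At a local maximum of $U-f$ with $\nabla f=0$, (17) gives $0\le-f_t\,\tau r^2/2+32|D^2f|r^2+o(r^2)$. Thus $f_t\le(64/\tau)|D^2f|$. ∎

## 5. Comparison for the limit equation

**Proposition 9.** *Let $u$ be a subsolution of (3) with stress $\sigma_1$, and $w$ a supersolution with stress $\sigma_2$. Suppose*

$$\sigma_1(t,x)-\sigma_2(t,y)\le A|x-y|+\delta(t)$$

*with $\delta\ge0$ continuous, and $u(0,\cdot)\le u_0\le w(0,\cdot)$ for some $u_0\in BUC$.*

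**(a)** *If $\delta=0$, then $u\le w$.*

**(b)** *There is $\Gamma=\Gamma(A)>0$ such that, if $u_0$ is $L_0$-Lipschitz,*

$$u(t,x)-w(t,x)\le L_0\Big(\Gamma\int_0^te^{\Gamma s}\delta(s)^4ds\Big)^{1/4}.$$

*Proof.* Put $R(t,z)^4=e^{\Gamma t}|z|^4+\Gamma\int_0^te^{\Gamma s}\delta^4ds$. We show that, for every $\eta>0$,

$$u(t,x)-w(t,y)\le m_\eta+\frac{R(t,x-y)^4}\eta,\qquad m_\eta:=\sup_{x,y}\Big(u_0(x)-u_0(y)-\frac{|x-y|^4}\eta\Big)\ge0. \tag{18}$$

Part (a) follows because $m_\eta\to0$ as $\eta\to0$. For (b), use $m_\eta\le\sup_{r\ge0}(L_0r-r^4/\eta)$ and optimize in $\eta$, which bounds the right side of (18) by $L_0R$.

*Penalization.* Approximating $\delta$ from above, we may assume that it is smooth. Suppose (18) fails at some time less than $T$. Take $0\le\chi\in C_b^\infty(\mathbb R^n)$ with $\chi(0)=0$ and $\chi>\|u\|_\infty+\|w\|_\infty$ outside $B_1$. For some $\theta>0$ and all small $\zeta>0$, the function

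$$\Xi=u(t,x)-w(t,y)-\frac{R(t,x-y)^4}\eta-\frac\theta{T-t}-\chi(\zeta x)$$

has a maximum larger than $m_\eta$. Its maximum points form a compact subset of $(0,T)\times\mathbb R^{2n}$, on which $|x-y|\le C$. In this proof, constants $C$ are independent of $\zeta$.

*Regularization.* Replace $u$ by the sup-convolution $u^\iota(P)=\sup_{P'}\{u(P')-|P-P'|^2/\iota\}$, and $w$ by the analogous inf-convolution $w_\iota$. The resulting functions $\Xi^\iota$ decrease to $\Xi$ as $\iota\downarrow0$. Their maximum points therefore accumulate only at those of $\Xi$.

If the supremum defining $u^\iota(P)$ is attained at $P'$, then $|P-P'|\le C\sqrt\iota$ and

$$u(P'+\cdot)-u(P')\le u^\iota(P+\cdot)-u^\iota(P).$$

So test functions transfer from $P$ to $P'$, and $\mathcal Iu(P')\le\mathcal Iu^\iota(P)$. Choose $\iota=\iota(\zeta)$ small. Then, near the maximum points, $u^\iota$ satisfies (i) and (ii) with stress $\sigma_1+\zeta$. Likewise $w_\iota$ satisfies the reverse inequalities with stress $\sigma_2-\zeta$.

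The function $\Xi^\iota$ is locally semiconvex. Make one maximum strict by adding a small bump, and then add small linear functions multiplied by a cutoff. By Jensen's lemma, the resulting global maximum points fill a set of positive measure [CIL, Lemma A.3 and its proof]. Alexandrov's theorem then provides $\pi\in C_c^\infty$ with $\|\pi\|_{C^2}\le\zeta$ such that $\Xi^\iota-\pi$ has a global maximum at a point $(t,x,y)$ where $u^\iota$ and $w_\iota$ are twice differentiable. This point can be taken as close as we wish to a maximum point of $\Xi^\iota$.

*Information at the maximum.* Put $z=x-y$ and $p=4e^{\Gamma t}|z|^2z/\eta$. Both $\nabla u^\iota$ and $\nabla w_\iota$ equal $p+O(\zeta)$, and

$$\partial_tu^\iota-\partial_tw_\iota\ge\frac\theta{T^2}+\frac{\Gamma e^{\Gamma t}}\eta\big(|z|^4+\delta(t)^4\big)-\zeta. \tag{19}$$

Let $X=D^2u^\iota-C\zeta\,\mathrm{Id}$, $Y=D^2w_\iota+C\zeta\,\mathrm{Id}$ and $B=12e^{\Gamma t}|z|^2/\eta+\zeta$. Then $Xe\cdot e-Ye'\cdot e'\le B|e-e'|^2$ for all vectors $e,e'$. In particular $Y\ge-B\,\mathrm{Id}$. Hence

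$$Ze\cdot e=\min_{e'}\big(Ye'\cdot e'+2B|e-e'|^2\big)$$

defines a symmetric matrix with $X\le Z\le Y$ and $|Z|\le2B$.

Varying $x$ and $y$ separately shows that $\mathcal Iu^\iota\le C$ and $\mathcal Iw_\iota\ge-C$. Translating them together shows that $\mathcal Iu^\iota-\mathcal Iw_\iota\le C\zeta$. Thus the number $I=\min(\mathcal Iw_\iota,C)$ is bounded and satisfies

$$\mathcal Iu^\iota-C\zeta\le I\le\mathcal Iw_\iota.$$

*Conclusion.* Test $u^\iota$ and $w_\iota$ with their own first derivatives and with spatial Hessians $Z\pm(C+1)\zeta\,\mathrm{Id}$. Let $\zeta\to0$ along a sequence on which $t,z,Z,I$ and the two stresses converge.

If $z\to0$, the gradients and the test Hessians tend to zero. By (i), (ii) and (7), the left side of (19) has upper limit at most $0$. This is a contradiction.

Otherwise $p$ has a nonzero limit, and the curvature and nonlocal terms cancel. The left side of (19) then has upper limit at most

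$$c_0a(p)\big(A|z|+\delta(t)\big)\le C(A)\,\frac{e^{\Gamma t}}\eta\big(|z|^4+\delta(t)^4\big),$$

where $C(A)$ depends only on $A$, $c_0$ and $g$. With $\Gamma=C(A)$ this contradicts (19). ∎

## 6. Proof of Theorem 1

**Proposition 10.** *Assume (2) and $N\to\infty$. Let $\mathcal P[u^\varepsilon]=\sigma^\varepsilon$, with $u^\varepsilon/N$ and $\sigma^\varepsilon$ uniformly bounded. Suppose that $\limsup^*\sigma^\varepsilon\le\sigma$, with $\sigma$ as in the Definition, and that $u_0^\varepsilon/N\to u_0$ locally uniformly. Then $\bar u=\limsup^*u^\varepsilon/N$ is a subsolution of (3), and $\bar u(0,\cdot)\le u_0$.*

*Proof.* **Step 1: initial data and condition (ii).** Apply Lemma 7(a) at $t_0=0$ with $k_\varepsilon=\lceil N\theta\rceil$, where $\theta>\max_{\overline B_{8r}(x_0)}u_0$. Letting $r\to0$ gives $\bar u(0,x_0)\le u_0(x_0)$.

The same argument at $t_0>0$, with $\theta>\max_{\overline B_{8r}(x_0)}\bar u(t_0,\cdot)$, shows that $\bar u$ satisfies (17). So (ii) holds by Lemma 8.

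**Step 2: setup for condition (i).** Let $\bar u-f$ have a local maximum at $P_0=(t_0,x_0)$, with $t_0>0$ and $p=\nabla f(P_0)\ne0$. We may assume that $f\in C_b^\infty$, that the maximum is strict, and that $f(P_0)=0$. Subtracting $\lfloor N\bar u(P_0)\rfloor$ from $u^\varepsilon$, we may also assume $\bar u(P_0)=0$.

Put $c=f_t(P_0)/a(p)$ and $\kappa_0=\kappa(p,D^2f(P_0))$. If (i) fails, there is $F\in\mathbb R$ with

$$\alpha\,\mathcal I\bar u(P_0)+\beta\kappa_0+\sigma(P_0)<F<c/c_0. \tag{20}$$

Choose $M$ with $\mu M>F+2\beta|\kappa_0|$, and take $\psi$ from Lemma 5.

Let $c_1=|p|/2$. Let $r$ be small, so that $|\nabla f|\ge c_1$ on $Q=\overline{Q_{2r}(P_0)}$ and $\bar u<f$ on $Q\setminus\{P_0\}$. Put $\rho=Cr$, with $C$ chosen so that $|f|\le\rho/2$ on $Q$. Constants $C$ below do not depend on $r$.

**Step 3: sliding a window of layers.** Let $J=\lceil\rho N\rceil$. For $|y|\le\rho/2$, take the levels

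$$s_j=j/N-y,\qquad|j|\le J.$$

Thus $h=1/N$ and $m=2J+1$. Let $v_y$ be the function (11) minus the integer $J$, and let $T_\rho$ denote truncation to $[-\rho,\rho]$.

For $j\ne i$ we have $|(\phi-H)(\xi_j)|\le C\varepsilon N\to0$. Counting the levels below $f$ therefore gives

$$v_y/N-T_\rho(f+y)\to0\quad\text{uniformly in }(t,x)\text{ and }y. \tag{21}$$

Pass to a sequence $\varepsilon\to0$ realizing the upper limit $\bar u(P_0)$. Then $\max_Q(u^\varepsilon-v_y)/N\to-y$, uniformly in $y$. By continuity in $y$, there are $y_\varepsilon\to0$ such that $v=v_{y_\varepsilon}$ satisfies $\max_Q(u^\varepsilon-v)=0$. By strictness, the points $P_\varepsilon$ where this maximum is attained converge to $P_0$.

By (8), (21) and Fatou's lemma,

$$\limsup\mathcal P[v](P_\varepsilon)\le\sigma(P_0)+\alpha\,\mathcal I^{>r}\bar u(P_0)-\alpha\,\mathcal I^{>r}[T_\rho f](P_0).$$

The function $z\mapsto T_\rho(p\cdot z)$ is odd, so

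$$|\mathcal I^{>r}[T_\rho f](P_0)|\le\int\min(C|z|^2,2\rho)K(z)\,dz\le C\sqrt r.$$

The error in Lemma 6 satisfies $\limsup|E|\le C_f\alpha\sqrt{2\rho}\le C\sqrt r$. In view of (20), we can fix $r$ so small that

$$\limsup\big(\mathcal P[v]-E\big)(P_\varepsilon)<F-\beta\kappa_0. \tag{22}$$

**Step 4: the neighbouring layers cancel.** Write $f(P_\varepsilon)+y_\varepsilon=(i+\theta)/N$, where $i$ is the nearest index. Then $|\theta|\le\frac12$ and $i=o(N)$. At $P_\varepsilon$,

$$S=\frac N{b\Lambda}\sum_{|j|\le J,\ j\ne i}\frac1{j-i-\theta}.$$

The two terms with $j-i=\pm l$ add up to $2\theta/(l^2-\theta^2)$. There remain $2|i|$ unpaired terms, each of modulus at most $1/(J-|i|)$. Hence

$$|S|\le C|\theta|+o(1),\qquad\text{where }\theta=\varepsilon N\xi/b.$$

So $S$ is bounded, which justifies the use of Lemma 6. Moreover $S\to0$ if $\xi=\xi(P_\varepsilon)$ stays bounded.

**Step 5: contradiction.** Pass to a subsequence along which $\xi\to\xi_*\in[-\infty,\infty]$.

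If $\xi_*$ is finite, then $S\to0$ and $\ell(\varepsilon+\varepsilon|\xi|)/\Lambda\to\beta$. Now (12) and (22) give

$$c\,\phi'(\xi_*)+\mathcal L[M+\psi](\xi_*)<F,$$

contrary to the choice of $\psi$.

If $\xi_*$ is infinite, then $\phi'(\xi)\to0$, $W''(\phi(\xi))\to\mu$ and $\mathcal L[M+\psi](\xi)\to\mu M$. Now (12) and (22) give $\mu M-\beta|\kappa_0|<F-\beta\kappa_0$, contrary to the choice of $M$. ∎

*Proof of Theorem 1.* By (9), $u^\varepsilon/N$ is uniformly bounded. By Proposition 10 and symmetry, $\bar u$ is a subsolution and $\underline u=\liminf_*u^\varepsilon/N$ is a supersolution, with $\bar u(0,\cdot)\le u_0\le\underline u(0,\cdot)$. Proposition 9(a) gives $\bar u\le\underline u$. So the two limits coincide with a continuous solution, and the convergence is locally uniform. Uniqueness also follows from Proposition 9(a). ∎

## 7. Proof of Theorem 2

The solution $w$ exists by Theorem 1, applied with $N=\sqrt\Lambda$. By symmetry and integer translation, it suffices to prove part 1 with $k=0$. By (9), $|u^\varepsilon|\le L$ for some $L$.

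Consider the open set

$$\Omega=\{(t,x):\ t>0,\ \limsup{}^*u^\varepsilon(t,x)<\gamma_+\}.$$

Applying Lemma 7(b) in a small cylinder around each point of $\Omega$ shows that

$$u^\varepsilon\le O(\lambda)\quad\text{on compact subsets of }\Omega. \tag{23}$$

Define $U=1-1_\Omega$ for $t>0$, and $U(0,\cdot)=1_{\{w_0\ge0\}}$. The hypothesis on $u_0^\varepsilon$ and Lemma 7(b) show that $U$ is upper semicontinuous up to $t=0$. By (23) and Lemma 7(b) with $\gamma=\gamma_+/2$, $U$ satisfies (17), and hence (ii).

To prove (i), let $U-f$ have a strict local maximum at a point $P_0$ with positive time, where $f\in C_b^\infty$, $f(P_0)=0$ and $\nabla f(P_0)\ne0$. Then $P_0\notin\Omega$, since $U$ is locally constant in $\Omega$. Suppose (i) fails. There are then $r,c_1>0$ and numbers $c>c_0F$ such that, on $Q=\overline{Q_{2r}(P_0)}$,

$$|\nabla f|\ge c_1,\qquad f_t/a(\nabla f)\ge c,\qquad\beta\kappa_f+\sigma\le F,\qquad\{f\le0\}\setminus\{P_0\}\subset\Omega.$$

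For small $\rho>0$, the compact set

$$D=Q\cap\Big(\{f\le-\rho\}\cup\big(\{f\le2\rho\}\setminus Q_r(P_0)\big)\Big)$$

lies in $\Omega$. By (23), we can choose $M$ so large that $u^\varepsilon<M\lambda$ on $D$ for small $\varepsilon$, and also $\mu M>F+2\beta\max_Q|\kappa_f|$. Take $\psi$ from Lemma 5.

Fix an integer $m>L$ and put $h=\Lambda^{-1/2}$. For $y\in[-2\rho,\rho]$, let $v_y$ be the function (11) with levels $s_j=y+jh$, $1\le j\le m$.

For small $\varepsilon$ we have $\phi+\lambda\psi>0$, so $v_y\ge M\lambda>u^\varepsilon$ on $D$. Also $v_y\to m>L$ uniformly on $\{f\ge y+\rho\}$. Consequently:

* $u^\varepsilon<v_y$ on $Q\setminus Q_r(P_0)$, for every $y$;
* $u^\varepsilon<v_{-2\rho}$ on all of $Q$.

On the other hand, $v_\rho\to0$ uniformly near $P_0$, while $\limsup^*u^\varepsilon(P_0)\ge\gamma_+$. Along a sequence $\varepsilon\to0$, some $v=v_{y_\varepsilon}$ therefore touches $u^\varepsilon$ from above in $Q$, at a point $P_\varepsilon\in Q_r(P_0)$. By (8),

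$$\mathcal P[v](P_\varepsilon)\le\sigma(P_\varepsilon)+O(1/\Lambda).$$

In Lemma 6 we now have $S=O(\Lambda^{-1/2})$ and $E=O(\Lambda^{-3/4})$. Pass to a subsequence along which $\xi(P_\varepsilon)\to\xi_*$. If $\xi_*$ is finite, (12) gives $c\phi'(\xi_*)+\mathcal L[M+\psi](\xi_*)\le F$. If it is infinite, (12) gives $\mu M\le F+2\beta\max_Q|\kappa_f|$. Both are impossible, so $U$ is a subsolution.

Since $\alpha=0$, (7) shows that $e^w$ is a solution of (3). As $U(0,\cdot)\le e^{w_0}$, Proposition 9(a) gives $U\le e^w$. Hence $\{t>0,\ w<0\}\subset\Omega$, and (23) completes the proof. ∎

## 8. Proof of Theorem 3

For a bounded continuous $z=(z_k)$, put

$$\sigma_k[z]=\sigma_k+\alpha\sum_lG_{kl}*z_l.$$

This stress is bounded and continuous. It is Lipschitz in $x$, with a constant controlled by $\|z\|_\infty$. Theorem 1 provides the solution $\Phi_k[z]$ of (3) with stress $\sigma_k[z]$ and datum $u_{0,k}$. By definition, the solutions of the limit system are the fixed points of $\Phi$. Comparison with constants gives $|\Phi_k[z]|\le\|u_{0,k}\|_\infty$.

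*Well-posedness.* Let $z,z'$ lie in a fixed bounded set, and suppose $|z-z'|\le\delta(t)$ with $\delta$ continuous. Proposition 9(b) gives

$$|\Phi[z]-\Phi[z']|\le(\mathcal T\delta)(t):=\Big(Ce^{\Gamma t}\int_0^t\delta^4ds\Big)^{1/4}.$$

For a constant $\delta_0$, induction gives

$$(\mathcal T^j\delta_0)(t)^4\le\delta_0^4\,(Cte^{\Gamma t})^j/j!. \tag{24}$$

So the Picard iterates converge, uniformly on bounded time intervals, to a fixed point $u$. The same estimate shows that it is unique.

*Uniform bounds.* Each $u_k^\varepsilon$ solves the scalar equation with stress

$$\sigma_k^\varepsilon=\sigma_k+\frac N\Lambda\sum_lG_{kl}*\frac{u_l^\varepsilon}N.$$

Let $BN$ bound all the initial data. As long as $\max_k\|u_k^\varepsilon(t)\|_\infty\le BN+3$, the stresses are bounded independently of $\varepsilon$. For small $\varepsilon$, (9) then improves the bound to $BN+2$. By continuity in time, this bound holds for all $t$.

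*Convergence.* Let $\bar u_k$ and $\underline u_k$ be the half-relaxed limits of $u_k^\varepsilon/N$. Suppose that, for a continuous $\delta$ and all $k$,

$$u_k-\delta(t)\le\underline u_k\le\bar u_k\le u_k+\delta(t). \tag{25}$$

Fatou's lemma gives

$$\sigma_k[u]-C\delta\le\liminf{}_*\sigma_k^\varepsilon\le\limsup{}^*\sigma_k^\varepsilon\le\sigma_k[u]+C\delta.$$

By Proposition 10 and symmetry, $\bar u_k$ is a subsolution with stress $\sigma_k[u]+C\delta$, and $\underline u_k$ is a supersolution with stress $\sigma_k[u]-C\delta$. Moreover $\bar u_k(0,\cdot)\le u_{0,k}\le\underline u_k(0,\cdot)$. Comparing each of them with $u_k$ by Proposition 9(b), we obtain (25) with $\mathcal T\delta$ in place of $\delta$.

Since (25) holds for a large constant $\delta_0$, iteration and (24) give $\bar u_k=\underline u_k=u_k$. ∎
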